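\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,enumerate,hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\Aff{{\mathbb A}}
\def\Gm{{\mathbb G}_m}
\def\OO{{\mathcal O}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\Zbar{{\overline{\mathbb Z}}}
\def\Qtr{{\mathbb Q^{\operatorname{tr}}}}
\def\Ztr{{\mathbb Z^{\operatorname{tr}}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
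\newtheorem{remark}[theorem]{Remark}

\title{Hilbert's Tenth Problem for rings of integers in infinite extensions of $\Qtr(i)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Hilbert's Tenth Problem is decidable over the ring of integers of the maximal abelian extension of $\Qtr$, the field of all totally real numbers, even though $\ZZ$ is first-order definable in this ring. More generally, let $L\subseteq\Qbar$ contain an infinite Galois extension of $\Qtr(i)$. We prove a local-global principle for integral points on normal affine varieties over $L$, in which the only obstruction comes from the units of the coordinate ring. It follows that Hilbert's Tenth Problem over $\OO_L$ is decidable whenever $L$ and its degree are given effectively. Unlike in earlier decidability results, Rumely's local-global principle is not required to hold in $\OO_L$.
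\end{abstract}
\maketitle

\section{Introduction}

\subsection{A motivating example}
Let $\Qtr$ be the field of totally real algebraic numbers and $\Ztr$ its ring of integers. J.~Robinson \cite{Rob62} proved that $\Ztr$ is undecidable. Springer \cite{Spr24} deduced the same for the ring of integers of $\Qtr(i)$, by using units to define $\Ztr$ existentially. Our starting point is that, one step further up, existential and first-order definability behave in opposite ways.

\begin{theorem}\label{thm:intro_example}
Let $L$ be the maximal abelian extension of $\Qtr$.
\begin{enumerate}[(a)]
\item There is an algorithm which decides whether a system of polynomial equations over $\OO_L$ has a solution in $\OO_L$.
\item $\ZZ$ is first-order definable in $\OO_L$, so the first-order theory of $\OO_L$ is undecidable.
\end{enumerate}
\end{theorem}

In other words, one can decide whether a system has an integral solution in some abelian extension of some totally real number field. By Matiyasevich's theorem, part (a) rules out every existential definition or interpretation of $\ZZ$ in $\OO_L$. We know of no earlier example of a ring of algebraic integers which defines $\ZZ$ and over which Hilbert's Tenth Problem is decidable.

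\subsection{Main results}
Call a field $L\subseteq\Qbar$ \emph{wide} if it contains an infinite Galois extension of $\Qtr(i)$. We say that $n$ \emph{divides} $[L:F]$ if it divides the degree of some finite subextension. Fix a computable presentation of $\Qbar$.

\begin{theorem}[Theorem \ref{thm:H10}]\label{thm:intro_H10}
Let $L$ be wide. Suppose that $L$ is a decidable subset of $\Qbar$ and that the set of divisors of $[L:\Qtr(i)]$ is decidable. Then Hilbert's Tenth Problem over $\OO_L$, with coefficients in $\OO_L$, is decidable.
\end{theorem}

The algorithm rests on a description of the varieties which have integral points. For a finite place $v$ of $\Qbar$, let $\OO_v\subseteq\Qbar$ be its valuation ring. For a closed subvariety $X\subseteq\Aff^N$ and a ring $R\subseteq\Qbar$, put $X(R)=X(\Qbar)\cap R^N$.

\begin{theorem}[Theorem \ref{thm:LGP}]\label{thm:intro_LGP}
Let $L$ be wide, and let $X\subseteq\Aff^N$ be a normal, geometrically integral, closed subvariety over $L$. Let $u=(u_1,\dots,u_r)$ represent a basis of $L[X]^\times/L^\times$, and put
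\[
U_v=\Big\{\prod_j u(P_j)^{n_j} : P_j\in X(\OO_v),\ n_j\in\ZZ,\ \sum_j n_j=1\Big\}.
\]
Then $X(\OO_L)$ is nonempty if and only if some $t\in(L^\times)^r$ lies in $U_v$ for every $v$. In that case $X(\OO_L)$ is Zariski dense.
\end{theorem}

If $r=0$, or if every integer divides $[L:\Qtr(i)]$, the criterion says only that $X$ has a point over the ring $\Zbar$ of all algebraic integers (Corollary \ref{cor:big}). For instance, an absolutely irreducible system over $\ZZ$ which is solvable in $\Zbar$ is already solvable in the integers of $K(i,\sqrt[n]{2})$, for some $n$ and some totally real number field $K$.

Theorem \ref{thm:intro_LGP} also shows that neither $\ZZ$ nor $\Ztr$ is existentially definable in $\OO_L$ for any wide $L$ (Corollary \ref{cor:dioph}). Its conclusion fails for every finite extension of $\Qtr(i)$ (Remark \ref{rem:finite}). Among Galois extensions of $\Qtr(i)$, the hypothesis is therefore the best possible.

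\subsection{Proof method: Curves of large capacity}
All of our points come from Rumely's Fekete--Szeg\H{o} theorem with local rationality conditions \cite{Rum13}, which builds on work of Cantor \cite{Can80}. It produces totally real integral points on an affine curve if a certain quantity is negative at every point at infinity. The work lies in finding such curves, and we give two constructions.

The first, in Section \ref{sec:semiab}, proves strong approximation for semi-abelian varieties without characters. It uses the fact, noticed by Chambert-Loir \cite{CL00}, that canonical heights take negative values on the boundary of a non-split semi-abelian variety. We apply it to generalized Jacobians, which enter as in Moret-Bailly's work \cite{MB89}, to obtain integral divisors of degree one.

The second, in Section \ref{sec:points}, turns a divisor of degree one into a point. We move the divisor in a family and twist the Galois closure of that family, as in the usual twisting argument of field arithmetic. A lemma on involutions in profinite groups lets us choose the twist so that every point at infinity is real at some place. This is the only step which needs $L$ to be wide.

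\subsection{A comparison with earlier work}
Rumely \cite{Rum86} solved Hilbert's Tenth Problem over $\Zbar$ by means of a local-global principle, and van den Dries \cite{vdD88} treated the full theory. Jarden and Razon \cite{JR98} extended the principle to random large fields, and Darni\`ere \cite{Dar00} proved the decidability of $\OO_{\Qtr(i)}[1/p]$. In these rings the local-global principle has no obstruction. In the ring of Theorem \ref{thm:intro_example} there is an obstruction, and it is strong enough to define $\ZZ$.

In the other direction, Hilbert's Tenth Problem is undecidable over the ring of integers of every number field \cite{KP24,ABHS26}. Mazur, Rubin and Shlapentokh \cite{MRS24} used congruences between units to give a first-order definition of $\ZZ$ in $\OO_L$ whenever some integer does not divide $[L:\QQ]$. First-order definitions for abelian extensions of $\QQ$ were found recently \cite{Spr26,MRS26}. Our proof of Theorem \ref{thm:intro_example}(b) is a short adaptation of the method of \cite{MRS24}, combined with the real units of \cite{Spr24}. The main contribution here is the decidability, which shows that definitions of this kind cannot always be made existential.

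We do not settle the case of the maximal solvable extension of $\QQ$, or of $K^{\mathrm{ab}}$ for a fixed number field $K$. These fields do not contain $\Qtr$.

\section{Skolem problems over $\Qtr$}

From now on $k=\Qtr$, and $M$ denotes a finite extension of $k(i)$. The letter $v$ denotes a finite place of $\Qbar$, with completion $\CC_v$. We write $G_F=\Gal(\Qbar/F)$. The complex conjugations form a closed conjugacy class in $G_\QQ$ which topologically generates $G_k$. A $k$-variety is \emph{real} if every complex conjugation fixes one of its $\Qbar$-points.

Define $\varepsilon(\sigma)=\pm1$ by $\sigma(i)=\varepsilon(\sigma)i$. Let $T$ be the norm one torus of $k(i)/k$. We identify $T(\Qbar)$ with $\Qbar^\times$. Then $T(k)$ consists of the numbers whose conjugates all have absolute value $1$.

\subsection{Domains}
\begin{definition}
Let $Y$ be a variety over $F\subseteq\Qbar$. A \emph{domain} on $Y$ is a family of nonempty $v$-adically open sets $\Omega_v\subseteq Y(\Qbar)$ with the following property. There are a number field $K\subseteq F$ and a model $\mathcal Y$ of $Y$, of finite type over some $\OO_K[1/n]$, such that
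\[
\sigma\Omega_v=\Omega_{\sigma v}\ \text{ for }\sigma\in G_K,\qquad \Omega_v\supseteq\mathcal Y(\OO_v)\ \text{ for }v\nmid n.
\]
A point is \emph{$\Omega$-integral} if it lies in every $\Omega_v$. We say that $Y$ is \emph{Skolem} over $F$ if every domain has an $\Omega$-integral $F$-point.
\end{definition}

\begin{lemma}\label{lem:formal}
Let $f:Y\to Z$ be a morphism over $F$.
\begin{enumerate}[(a)]
\item The preimage of a domain is a domain, provided that it is nonempty at every $v$.
\item Suppose that $f$ is smooth and surjective. Then the image of a domain is a domain. If $Z$ and the fibres over $Z(F)$ are Skolem, then so is $Y$.
\item For $F/F_0$ finite, a domain on $Y$ induces a domain on $\Res_{F/F_0}Y$ with the same integral points.
\item If $Y$ is geometrically irreducible and Skolem, the integral $F$-points of any domain are Zariski dense.
\end{enumerate}
\end{lemma}
\begin{proof}
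Morphisms spread out to models, which gives (a). The ring $\OO_v$ is strictly henselian. So smooth morphisms are open, and smooth surjections of models are onto on $\OO_v$-points. This gives (b). For (c), use the product of the sets $\sigma\Omega_{\sigma^{-1}v}$ over $\sigma\in G_{F_0}/G_F$. For (d), remove a given proper closed subset and its conjugates from $\Omega_v$ for all $v\mid2$.
\end{proof}

We use the following two special cases of \cite[Th\'eor\`eme 1.3]{MB89}. The first is due to Rumely \cite{Rum86}.

\begin{theorem}\label{thm:MB}
\leavevmode
\begin{enumerate}[(a)]
\item Every irreducible variety over $\Qbar$ is Skolem over $\Qbar$. Consequently, the $\Omega$-integral points are dense in each $\Omega_v$.
\item Let $\Omega$ be a domain on a smooth, geometrically connected, real $k$-variety, and let $n\geq1$. Then some $k$-point lies in $\Omega_v$ for all $v\mid n$. In particular such a variety has a $k$-point, and it is Skolem if it is projective.
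\end{enumerate}
\end{theorem}

\subsection{Curves with real points at infinity}
Let $\overline C$ be a smooth, projective, geometrically connected curve over a totally real number field $K$. Let $\mathfrak X$ be a nonempty finite Galois-stable set of points, called \emph{poles}. For each place $w$ of $K$, take a nonempty set $E_w$, bounded away from $\mathfrak X$, of the following kind.
\begin{itemize}
\item For real $w$, it is a finite union of compact arcs in $\overline C(K_w)$.
\item For finite $w$, it is a Galois-stable finite union of closed balls, or of sets $\{|f|\leq1\}$ with $f$ a nonconstant rational function, in $\overline C(\CC_w)$.
\item For almost all $w$, it consists of the points whose reduction is not that of a pole.
\end{itemize}

Let $G_w(z,q)\geq0$ be the Green's function of $E_w$ with pole $q$, and fix uniformizers $\tau_q$. The \emph{Green's matrix} $\Gamma$ is indexed by the poles. Its entries are sums over the places $w$ of $K(\mathfrak X)$, weighted as for the absolute Weil height. Off the diagonal one sums $G_w(q,q')$. On the diagonal one sums the Robin constants
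\[
\lim_{z\to q}\big(G_w(z,q)+\log|\tau_q(z)|_w\big).
\]
Green's functions decrease when $E_w$ grows. They also satisfy a pullback formula: if $E_w=f^{-1}(E')$, then $G(f(z),y;E')$ is the sum of the $G_w(z,q)$ over $q\in f^{-1}(y)$, counted with multiplicity. See \cite{Rum89,Rum13}.

\begin{theorem}[{\cite[Theorem 0.3]{Rum13}}]\label{thm:FS}
Suppose there are $m_q>0$ with $\sum_{q'}\Gamma_{qq'}m_{q'}<0$ for every pole $q$. Then infinitely many points of $\overline C(\Qbar)$ have all their conjugates in $E_w$ for every $w$. These points are rational over $k$.
\end{theorem}

The hypothesis in \cite{Rum13} is that the Cantor capacity exceeds $1$. This means that $\Gamma$ has negative value as a matrix game, which our hypothesis implies.

\begin{prop}\label{prop:curves}
\leavevmode
\begin{enumerate}[(a)]
\item Let $C$ be a smooth, geometrically connected, real affine curve over $k$. If each point at infinity is fixed by some complex conjugation, then $C$ is Skolem over $k$.
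\item Let $\Omega$ be a domain on $T$. If $p\Omega_v=\Omega_v$ for some prime $p$ and some $v\mid p$, then $\Omega$ has an integral $k$-point.
\end{enumerate}
\end{prop}
\begin{proof}
Descend the curve and the domain to a totally real number field, and take the points at infinity as poles. For almost all finite $w$, the algebraic points of the standard set $E_w$ lie in the domain. At the other finite places, take the conjugates of a small ball in the domain. At the real places take any arc. Enlarging these sets does not increase any entry of $\Gamma$. It therefore suffices to enlarge them, inside the domain, so that a given diagonal entry tends to $-\infty$.

(a) The pole $q$ is real at some archimedean place. Choose a real local coordinate $\tau$ at $q$, fix a small $\delta_0$, and add the arc $I=\{\delta\leq\tau\leq\delta_0\}$. On the circle $|\tau|=2\delta_0$, the function $G_w(\cdot,q)$ is at most a constant $b$ independent of $\delta$. Inside the circle, the maximum principle bounds it by $b$ plus the Green's function of $I\subseteq\PP^1$ with pole $0$. So the Robin constant with respect to $\tau$ is at most $b-\log((\delta^{-1}-\delta_0^{-1})/4)$. Now let $\delta\to0$.

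(b) The poles are $0$ and $\infty$. For a fixed small $\delta$, the set $\Omega_v$ contains balls $|z-z_0|_v\leq\delta|z_0|_v$ with $|z_0|_v$ arbitrarily large. Such a ball has Robin constant $-\log(\delta|z_0|_v)$ at $\infty$. The pole $0$ is symmetric.
\end{proof}

In particular $\Aff^1$ is Skolem over $k$. By Lemma \ref{lem:formal}, affine spaces are Skolem over $k$ and over $M$.

\subsection{Tori}
\begin{prop}\label{prop:tori}
Let $T'$ be a torus over $k$. Let $T'_+$ be the subtorus generated by the cocharacters which are fixed by some complex conjugation. Then $T'/T'_+$ is a power of $T$, and every real $T'_+$-torsor is Skolem over $k$.
\end{prop}
\begin{proof}
Every complex conjugation acts by $-1$ on the cocharacters of $T'/T'_+$. So $G_k$ acts through $\varepsilon$, which gives the first claim.

A real torsor is trivial by Theorem \ref{thm:MB}(b). The torus $T'_+$ is a quotient of a product of tori $\Res_{F/k}\Gm$, where each $F$ is fixed by a complex conjugation. So it is enough to treat a domain $\Omega$ on one such torus.

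Choose $n$ so that, for $v\nmid n$, the set $\Omega_v$ contains all tuples $(y_\sigma)_{\sigma\in\Hom_k(F,\Qbar)}$ of $v$-adic units. Affine space is Skolem, so some $a\in F$ lies in $\Omega_v$ for $v\mid n$ and is integral away from $n$. Map the curve $C=\Aff^1\setminus\{-\sigma(a)\}_\sigma$ to the torus by $t\mapsto a+t$. The preimage of $\Omega_v$ contains $0$ if $v\mid n$. Otherwise it contains all but finitely many residue classes of $\OO_v$. Proposition \ref{prop:curves}(a) applies to $C$.
\end{proof}

\begin{corollary}\label{cor:TM}
Let $T_M$ be the kernel of the map $\Res_{M/k}\Gm\to T$ given by $(y_\sigma)\mapsto\prod y_\sigma^{\varepsilon(\sigma)}$. Then $T_M$, and every other fibre over $T(k)$, is Skolem over $k$.
\end{corollary}
\begin{proof}
The character $\varepsilon$ occurs once in the permutation representation on $\Hom_k(M,\Qbar)$. So it does not occur in the character group of the torus $T_M$, and $(T_M)_+=T_M$. The fibres are real because $z\mapsto z/\overline z$ maps $\CC^\times$ onto the circle.
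\end{proof}

\section{Semi-abelian varieties}\label{sec:semiab}

The torus $T$ is not Skolem, since the units in $T(k)$ are roots of unity. We now show that this obstruction disappears in a non-split extension.

\begin{prop}\label{prop:nonsplit}
Let $G$ be an extension over $k$ of an abelian variety $A$ by $T^r$, with $\Hom_k(G,T)=0$. Let $\Omega$ be a domain on $G$ such that every $\Omega_v$ meets $T^r$. Then $\Omega$ has an integral $k$-point.
\end{prop}

\begin{theorem}\label{thm:semiab}
Let $B$ be a semi-abelian variety over $M$ with $\Hom_M(B,\Gm)=0$. Then every $B$-torsor is Skolem over $M$.
\end{theorem}
\begin{proof}
The Weil restriction of a torsor to $k$ is real, so the torsor is trivial by Theorem \ref{thm:MB}(b). Let $T'$ be the toric part of $\Res_{M/k}B$, and put $G=(\Res_{M/k}B)/T'_+$. This is an extension of an abelian variety $A$ by some $T^r$. By Frobenius reciprocity, $\Hom_k(G,T)=0$.

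At each real place, $A(\RR)$ is connected because $M$ is totally imaginary. Hence $G(\RR)$ is connected too. It follows that the fibres of $\Res_{M/k}B\to G$ and of $G\to A$ over $k$-points are real. By Proposition \ref{prop:tori}, it suffices to show that $G$ is Skolem.

Given a domain on $G$, its image in $A$ has an integral $k$-point, and this point lifts to $G(k)$. Both facts follow from Theorem \ref{thm:MB}(b). After translating the domain by the lift, we can apply Proposition \ref{prop:nonsplit}.
\end{proof}

The rest of this section proves Proposition \ref{prop:nonsplit}. We may assume $r\geq1$. Put $d=\dim G$, and write $\hgt$ for the absolute logarithmic Weil height.

\subsection{A nearly round polytope}
The extension $G$ is given by points $Q_1,\dots,Q_r\in A^\vee(k(i))$ which are negated by complex conjugation. They are linearly independent over $\ZZ$, because $\Hom_k(G,T)=0$. Embed $A$ in $\PP^N$ by a symmetric very ample line bundle $H$. There are an integer $m_0\geq1$ and a homomorphism $y:\ZZ^r\to A(k(i))$, with $\overline y=-y$, such that the polarization of $H$ sends $y(e_j)$ to $m_0Q_j$. The N\'eron--Tate height
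\[
h(x)=\hat h_H(y(x))
\]
extends to a positive definite quadratic form on $\RR^r$.

For $P_1,\dots,P_r\in A$, consider the points $(\xi_1:\dots:\xi_r)\in\PP^{r(N+1)-1}$ such that, for some $P\in A$, each vector $\xi_j$ lies on the line representing $P+P_j$. They form a closed subvariety $V(P_1,\dots,P_r)$. There is a constant $\kappa$, depending only on $A\subseteq\PP^N$ and $r$, with the following property. Let $\xi$ be an isolated common zero of $d-1$ linear forms on $V(P_1,\dots,P_r)$. If the $P_j$ and the coefficients of the forms have height at most $b$, then
\begin{equation}\label{eq:kappa}
\hgt(\xi)\leq\kappa(b+1).
\end{equation}
Indeed, the isolated zeros form a variety which is quasi-finite over the space of parameters. Along a quasi-finite morphism, the height of a point is bounded linearly by the height of its image.

Fix $0<\epsilon<1/(2\kappa+1)$. Choose $R>0$ and a centrally symmetric simplicial lattice polytope $\Delta\subseteq\RR^r$, with $0$ in its interior, such that
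\begin{equation}\label{eq:round}
(1-\epsilon)R<h(x)<R,\qquad h(x-x')<\epsilon R
\end{equation}
whenever $x,x'$ are vertices of a common facet. To find one, take the convex hull of a fine symmetric net of rational points in general position just inside the ellipsoid $h=1$, and clear denominators. Let $I$ consist of $0$ and the vertices of $\Delta$.

\subsection{A sequence of curves}
For $n\geq1$ and $x\in\ZZ^r$, let $\mathcal Q_x$ be the line bundle $t_{ny(x)}^*H\otimes H^{-1}$, rigidified at the origin. Then $G_n=\Spec_A\bigoplus_x\mathcal Q_x$ is the pullback of $G$ under multiplication by $nm_0$ on $A$. So there is a homomorphism $G_n\to G$ over $k$ which is the identity on $T^r$.

Compactify the fibres of $G_n\to A$ by the toric variety of $\Delta$. This gives $\pi:\overline G_n\to A$ and an effective divisor $D$, supported on the whole boundary, with $\pi_*\OO(D)=\bigoplus_{x\in\Delta\cap\ZZ^r}\mathcal Q_x$.

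For $x\in I$, let $\eta_x$ be a vector of homogeneous coordinates for $ny(x)$. Take $\eta_0$ independent of $n$, and $\eta_{-x}=\overline{\eta_x}$. The coordinates of the map $P\mapsto P+ny(x)$ give a vector $\xi_x$ of sections of $\pi^*H(D)$. We scale it to have value $\eta_x$ at the identity, using the trivialization in which $\xi_0$ has value $\eta_0$.

The map $\xi=(\xi_x)_{x\in I}$ is a finite morphism from $\overline G_n$ to projective space, and it is unramified on $G_n$. The vector $\xi_0$ vanishes exactly along $D$. On the boundary component belonging to a facet $F$, we have $\xi_x=0$ for $x\notin F$. The image of this component lies in $V((ny(x-x_0))_{x\in F\cap I})$, where $x_0$ is any vertex of $F$. All of these objects vary in an algebraic family, with parameters $ny$ and $(\eta_x)$.

Choose a totally real number field $K$ over which $G$, $\Omega$ and $A\subseteq\PP^N$ are defined, with $y$ defined over $K(i)$. Let $\Sigma$ consist of the archimedean places of $K$ and the places above a finite set of primes containing $2$. We take $K$ and $\Sigma$ so large that the following hold.
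\begin{itemize}
\item The $\Sigma$-integers of $K(i)$ form a principal ideal domain.
\item Outside $\Sigma$, the embedded variety $A$ has good reduction, $\eta_0$ is primitive, and $\Omega_v$ contains the $\OO_v$-points of the semi-abelian model of $G$.
\item For each finite $w\in\Sigma$ and a chosen $v\mid w$, the set $\Omega_v$ contains a point $t_w\in T^r$ which is rational over $K_w$.
\end{itemize}
The last condition can be met by Krasner's lemma. For real $w$, put $t_w=1$.

Below, $O(1)$ denotes a quantity bounded independently of $n$, and $\|\cdot\|_w$ is the maximum norm. By the $\Sigma$-unit theorem, we can choose $\eta_x$ over $K(i)$ so that
\begin{equation}\label{eq:eta}
\log\|\eta_x\|_w=\begin{cases}0& \text{outside }\Sigma,\\ O(1)&\text{at finite places above }\Sigma,\\ n^2h(x)+O(1)&\text{at archimedean places.}\end{cases}
\end{equation}
At the archimedean places, rescale $\eta_x$ and $\xi_x$ by $e^{-n^2h(x)}$ for the purpose of taking limits. Pass to a subsequence along which $ny$ and the vectors $\eta_x$ converge at all places above $\Sigma$. For each $w\in\Sigma$ we obtain a limit of $(\overline G_n,\xi)$, defined over $K_w$.

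We cut $\overline G_n$ by $d-1$ equations of the form
\begin{equation}\label{eq:linear}
\sum_{x\in I}\langle a_x,\xi_x\rangle=0,\qquad a_{-x}=\overline{a_x}.
\end{equation}
For each $w\in\Sigma$, choose such a system over $K_w$ on the limit variety, general among those which vanish at $t_w$. Call its coefficients $a_x^w$. By Bertini's theorem it defines a smooth curve, which meets the boundary transversally at smooth points. The curve is connected because it is an intersection of ample divisors.

Since $h(x)<R$, strong approximation for the additive group gives $\Sigma$-integral coefficients $a_x$, depending on $n$, such that
\begin{equation}\label{eq:limits}
a_x\to a_x^w\quad(w\in\Sigma\text{ finite}),\qquad e^{-n^2(R-h(x))}a_x\to a_x^w\quad(w\text{ real}).
\end{equation}
We need one more property:
\begin{equation}\label{eq:finite}
\text{modulo each place outside $\Sigma$, the system \eqref{eq:linear} has finitely many zeros on $D$.}
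\end{equation}
It takes at least two conditions for a linear form to vanish on a variety of positive dimension. So the systems violating \eqref{eq:finite} form a closed subset $\mathfrak B$ of codimension at least two in the affine space of coefficients over $\OO_{K,\Sigma}$.

We perturb the coordinates of this affine space one at a time, adding $N_n\cdot2\cos(2\pi/p)$ for a large prime $p$. Here $N_n\in\ZZ$ is a $\Sigma$-unit which grows slowly and tends to $0$ at the finite places of $\Sigma$. When we fix one coordinate, the slice of $\mathfrak B$ again has codimension at least two, provided that we avoid finitely many values and finitely many residues at finitely many primes. This holds for large $p$, because the residues of $2\cos(2\pi/p)$ at a fixed prime have degree tending to infinity. After the last step the slice is empty. So \eqref{eq:finite} holds, and \eqref{eq:limits} still holds at every place above $\Sigma$.

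Let $C_n\subseteq\overline G_n$ be the resulting curve. It is defined over a totally real number field. For large $n$ it is smooth, geometrically connected and transversal to the boundary. Take its boundary points as poles, and write $D|_{C_n}=\sum m_qq$.

\subsection{The Green's matrix}
At each place put
\[
\lambda_w=\log\max_{x\in I}\frac{\|\xi_x\|_w}{\|\eta_x\|_w}-\log\frac{\|\xi_0\|_w}{\|\eta_0\|_w}.
\]
We will choose sets $E_w$ on $C_n$ and compare $g_w=\sum_qm_qG_w(\cdot,q)$ with $\lambda_w$.

\emph{Places outside $\Sigma$.} Here $\lambda_w$ is the intersection multiplicity with $D$ on the integral model of $\overline G_n$. Put $E_w=\{\lambda_w=0\}$. Its points are integral on $G_n$, so the algebraic ones map into $\Omega$.

By \eqref{eq:finite}, the divisor $D$ is finite over the base on the normalized closure of $C_n$. Hence some $\OO(jD)$ is globally generated there \cite[\S6.7, Theorem 1]{BLR90}. A general section vanishes nowhere on $D$. It is a function $f$ with polar divisor $j\sum m_qq$ and $\log^+|f|=j\lambda_w$. So $E_w=\{|f|\leq1\}$, and the pullback formula gives $g_w=\lambda_w$.

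\emph{Finite places above $\Sigma$.} The groups $G_n$ converge in a smooth family. So they have convergent charts at $t_w$, defined on the unit polydisc.

An analytic map from a disc to $G$ over $\CC_v$ has image in a single coset of the formal group, which is an open unit polydisc (compare \cite{Che94}). Indeed, the map lifts to the Raynaud uniformization. Its reduction in the abelian part is constant because abelian varieties contain no rational curves. Its reduction in the toric part is constant because this is true of any invertible function on a disc.

By the Schwarz lemma, the maps $G_n\to G$ therefore send the algebraic points of a smaller polydisc, of radius independent of $n$, into $\Omega_v$. For large $n$ this polydisc contains a ball of $C_n$ of fixed radius. Let $E_w$ be the union of its conjugates.

\emph{Real places.} The limit curve has a smooth real point at $t_w$. Let $E_w$ be a real arc of $C_n$ which converges to a fixed arc through that point.

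At all places above $\Sigma$ we then have
\begin{equation}\label{eq:bounded}
\lim_{z\to q}\big(g_w(z)-\lambda_w(z)\big)\leq O(1).
\end{equation}
To see this, note that the curves, the poles and the functions $\lambda_w$ converge in a smooth family. So we only need upper bounds for the local Green's matrices, taken with respect to convergent uniformizers. At a real place, the Green's function of an arc varies continuously with the Riemann surface. At a finite place, choose a function $f$ on the limit curve whose only pole is $t_w$, and which is injective and unramified on the set of poles $q$. If its degree is large, it deforms to $C_n$ by Riemann--Roch. For a fixed large $\rho$, the set $E_w$ contains the preimage of $E'=\{|z|\geq\rho\}$. Thus $G_w(z,q)\leq G(f(z),f(q);E')$, which gives the bound.

\begin{proof}[Proof of Proposition \ref{prop:nonsplit}]
Let $q$ be a pole, lying on the component of a facet $F$. The vector $\xi_0'=\tau_q^{-m_q}\xi_0$ is regular and nonzero at $q$, and it represents $\pi(q)$. Summing over all places, and using \eqref{eq:bounded}, \eqref{eq:eta} and \eqref{eq:round}, we get
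\begin{align*}
\sum_{q'}\Gamma_{qq'}m_{q'}
&\leq\sum_w\log\max_{x\in F\cap I}\frac{\|\xi_x(q)\|_w}{\|\eta_x\|_w}-\hgt(\pi(q))+O(1)\\
&\leq\hgt(\xi(q))-(1-\epsilon)Rn^2+O(1).
\end{align*}
The point $\xi(q)$ is an isolated zero of $d-1$ linear forms on $V((ny(x-x_0))_{x\in F\cap I})$. Only the coefficients $a_x$ with $x\in F$ occur in these forms. By \eqref{eq:round} and \eqref{eq:limits}, these coefficients and the points $ny(x-x_0)$ have height at most $\epsilon Rn^2+O(1)$. Now \eqref{eq:kappa} gives
\[
\sum_{q'}\Gamma_{qq'}m_{q'}\leq(\kappa\epsilon+\epsilon-1)Rn^2+O(1).
\]
This is negative for large $n$. Theorem \ref{thm:FS} yields a point of $C_n(k)$ whose image in $G$ is $\Omega$-integral.
\end{proof}

\section{From divisors to points}\label{sec:points}

Let $Y$ be a smooth, geometrically connected affine curve over $M$, with a domain $\Omega$. Let $\overline Y$ be its completion and $g$ its genus. Let $S=\overline Y\setminus Y$ have degree $s$. A divisor on $Y$ is \emph{$\Omega$-integral} if all of its geometric points are. The effective divisors of degree $m$ supported in $\Omega_v$ form a domain on $\Sym^mY$.

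\begin{theorem}\label{thm:points}
Let $L\supseteq M$ be wide. If $Y$ has an $\Omega$-integral divisor of degree one over $M$, then it has infinitely many $\Omega$-integral $L$-points.
\end{theorem}

\subsection{Involutions}
\begin{lemma}\label{lem:group}
Let $Z$ be an infinite closed set of involutions in a profinite group, such that $zz'z\in Z$ for all $z,z'\in Z$. Then there are closed subgroups $H$, acting continuously on arbitrarily large finite sets $\Lambda$, with the following property. For all $\alpha,\beta\in\Lambda$, some $z\in Z\cap H$ satisfies $z\alpha=\beta$.
\end{lemma}
\begin{proof}
For $z,z'\in Z$, every reflection of the dihedral group $\langle z,z'\rangle$ lies in $Z$. If the products $zz'$ have unbounded or infinite order, let the closure of such a group act on the vertices of a polygon.

Suppose next that $Z$ has arbitrarily large commuting subsets. For any $j$, take $2^j$ commuting elements which are linearly independent over $\mathbb F_2$. Let them act on $\mathbb F_2^j$ as the $2^j$ translations.

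Now assume that neither case occurs. Let $Q$ be a subgroup generated by commuting elements of $Z$, maximal subject to its centralizer $Z'$ in $Z$ being infinite. Then $Q$ is finite. Each $z\in Z'\setminus Q$ commutes with only finitely many elements of $Z'$.

We claim that some $z\in Z'\setminus Q$ is not isolated in $Z'$. Let $z_\infty$ be an accumulation point of $Z'$. We may assume $z_\infty\in Q$. Take any $z\in Z'\setminus Q$, and let $z'\to z_\infty$ in $Z'$. Then $z'zz'\to z$, and $z'zz'\neq z$ for all but finitely many $z'$. This proves the claim.

Fix such a $z$. Choose an open normal subgroup $V$ so that $z$ commutes with no other element of the infinite set $Z''=Z'\cap zV$. This set is again closed under mutual conjugation. For $z'\in Z''$, the product $zz'$ has odd order. Indeed, if it had order $2j$, then $z(zz')^j$ would be another element of $Z''$ commuting with $z$.

Hence each $z'\in Z''$ is conjugate to $z$ by a reflection in $\langle z,z'\rangle$. It follows that the product of any two elements of $Z''$ has odd order. So any two elements of $Z''$ are conjugate by an element of $Z''$. Let $H$ be the closed subgroup generated by $Z''$, acting by conjugation on the image of $Z''$ in a large finite quotient.
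\end{proof}

\begin{lemma}\label{lem:Lambda}
Let $L_0/k(i)$ be an infinite Galois extension and $N/k$ a finite Galois extension with $i\in N$. There are arbitrarily large finite sets $\Lambda$ equipped with the following data.
\begin{itemize}
\item A complex conjugation $c$ and an open subgroup $U\leq G_N$ with $cUc=U$.
\item A continuous action of $U/(U\cap G_{L_0})$ on $\Lambda$.
\end{itemize}
Moreover, for all $\alpha,\beta\in\Lambda$ there is $\gamma\in U$ such that $\gamma\alpha=\beta$ and $c\gamma$ is a complex conjugation.
\end{lemma}
\begin{proof}
The field $L_1=L_0\cap cL_0$ is independent of $c$ and Galois over $k$.

Suppose first that $L_0/L_1$ is infinite, and fix any $c$. The group $W=G_N\cap G_{cL_0}$ has infinite image in $\Gal(L_0/k(i))$. Let $\Lambda$ be its image in a large finite quotient. Let $U$ consist of the $\gamma\in G_N$ for which both $\gamma$ and $c\gamma c$ map into $\Lambda$, and let it act by translation. For $a\in W$, the element $cac$ fixes $L_0$. So $\gamma=ca^{-1}ca$ lies in $U$ and acts as $a$, while $c\gamma=a^{-1}ca$ is a complex conjugation.

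Otherwise $\Gal(L_1/k)$ is infinite. A finite normal set of involutions generates a finite group, so the complex conjugations have infinite image in $\Gal(L_1/k)$. Choose a coset $c_0G_N$ whose complex conjugations have infinite image $Z$, and apply Lemma \ref{lem:group}. We may assume $H$ is open, by multiplying it by a small open normal subgroup which acts trivially.

Let $U$ be the preimage of $H$ in $G_N$. Let $c\in c_0G_N$ be a complex conjugation mapping into $H$. Given $\alpha$ and $\beta$, choose another such conjugation $c'$ with $c'\alpha=c\beta$, and put $\gamma=cc'$.
\end{proof}

\subsection{Moving a divisor}
\begin{lemma}\label{lem:reduced}
Under the hypothesis of Theorem \ref{thm:points}, there is a reduced effective $\Omega$-integral divisor over $M$ of every large degree $m$.
\end{lemma}
\begin{proof}
The integral closed points have degrees with greatest common divisor one. So there is an effective integral divisor $D$ of degree $m$. Choose $f\in H^0(\overline Y,\OO(D-S))$ with polar divisor exactly $D$. Then $a\mapsto D+\dv(1+af)$ is a morphism $\Aff^1\to\Sym^mY$. The preimage of the domain contains $0$ at every place. It therefore contains all sufficiently divisible $a\in\ZZ$. The corresponding divisors are fibres of $f$, and almost all of them are reduced.
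\end{proof}

\begin{lemma}\label{lem:monodromy}
Let $\mathcal L$ be a line bundle of degree $m\geq2g+s+3$ on $\overline Y_\Qbar$, and fix a section $\varphi$ of $\mathcal L|_S$. Consider the variety of pairs consisting of a section of $\mathcal L$ which extends $\varphi$ and has simple zeros, and an ordering of those zeros.
\begin{enumerate}[(a)]
\item If $\varphi$ vanishes nowhere, this variety is irreducible.
\item If $\varphi$ vanishes at exactly one point $b$, it has $m$ components, given by the position of $b$ in the ordering.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the extensions of $\varphi$ span a linear system without base points which contains $H^0(\mathcal L(-S))$. This system maps $\overline Y$ birationally onto its image, and the extensions of $\varphi$ give a dense open set of hyperplanes. The monodromy group of the general hyperplane section of an integral curve is the full symmetric group \cite[Chapter III, \S1]{ACGH}. For (b), apply the same argument to $\mathcal L(-b)$ and $S\setminus\{b\}$.
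\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:points}]
Let $L_0\subseteq L$ be an infinite Galois extension of $k(i)$. Let $N/k$ be a finite Galois extension which contains $M$ and splits $S$. Take $c$, $U$ and $\Lambda$ from Lemma \ref{lem:Lambda}, with $m=|\Lambda|$ large. Take a reduced integral divisor $D$ of degree $m$ from Lemma \ref{lem:reduced}.

Put $E=M\cdot(L_0\cap\Qbar^U)$. Then $E\subseteq L$ and $U\leq G_E$. The groups $U$ and $G_E$ have the same image in $\Gal(L_0/k(i))$. So the action on $\Lambda$ extends to $G_E$, and $G_L$ acts trivially. Let $\mathcal A$ be the \'etale $E$-algebra with $\Hom_E(\mathcal A,\Qbar)=\Lambda$. We will map a curve satisfying Proposition \ref{prop:curves}(a) to $\Res_{\mathcal A/k}Y$.

\emph{Step 1: A family of divisors.} Let $F$ be the fixed field of $U\langle c\rangle$. For $a\in S(\Qbar)$, choose $t_a\in F$ so that the numbers $\rho(t_a)$, for $\rho\in\Hom_k(F,\Qbar)$ and $a\in S(\Qbar)$, are pairwise distinct. Call these numbers \emph{special}. For $b\in S(\Qbar)$ put
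\[
\varphi_b(t)=\prod_{\rho\in G_E/U}\big(t-\rho(t_{\rho^{-1}b})\big).
\]
These polynomials are monic of the same degree, and they depend $G_E$-equivariantly on $b$. By Riemann--Roch, there is a polynomial $f_t$ in $t$ with coefficients in $H^0(\overline Y_E,\OO(D))$, with leading coefficient the constant function $1$, such that $f_t(b)=\varphi_b(t)$ for all $b$.

Let $W$ be the Weil restriction to $k$ of the vector space $H^0(\overline Y_E,\OO(D-S))$. Its $\Qbar$-points are tuples $w=(w_\sigma)$ indexed by $\sigma\in\Hom_k(E,\Qbar)$. Define
\[
D_\sigma(w,t)=D^\sigma+\dv(f_t^\sigma+w_\sigma),\qquad D_\sigma(w,\infty)=D^\sigma.
\]
If $t$ is not special, no $D_\sigma(w,t)$ meets $S^\sigma$. If $t=\rho(t_a)$ with $\rho\in G_k$, exactly two of them do. They belong to $\sigma=\rho|_E$ and $\sigma=\rho c|_E$, which are distinct because $i\in E$. They meet the boundary only at $\rho(a)$ and $\rho c(a)$, respectively.

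\emph{Step 2: Ordering the points.} Consider the open subset of $W\times\PP^1$ where all $D_\sigma(w,t)$ are defined and reduced. Over it, let $\mathcal Z$ be the variety of points $(y_\theta)_{\theta\in\Hom_k(\mathcal A,\Qbar)}$ of $\Res_{\mathcal A/k}\overline Y$ which satisfy
\[
\sum_{\theta|_E=\sigma}y_\theta=D_\sigma(w,t)\quad\text{for all }\sigma.
\]
It is a finite \'etale cover of that open set, defined over $k$.

By Lemma \ref{lem:monodromy}(a), the fibre of $\mathcal Z$ over a general $t$ is geometrically irreducible. Hence so is $\mathcal Z$. Over $\Qbar$, a fixed ordering at $t=\infty$ is a section of the smooth morphism $\mathcal Z\to W$. So the fibre $\mathcal Z_w$ is geometrically irreducible for general $w$.

By Lemma \ref{lem:monodromy}(b), the geometric components of the fibre over $t=t_a$ are indexed by pairs $(\alpha,\beta)\in\Lambda^2$. They are given by
\[
\mathcal Z_{a,\alpha,\beta}:\quad y_\alpha=a,\quad y_{c\circ\beta}=c(a).
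\]
Descend $\mathcal Z$ to a totally real number field $K$, and these components to a finite extension $K_1$ of $K$. Hilbert's irreducibility theorem \cite[Corollary 12.2.3]{FJ08} gives a Zariski dense set of $w\in W(K)$ such that $G_{K_1}$ acts transitively on the fibre over $w$ of every $\mathcal Z_{a,\alpha,\beta}$. Fix a general such $w$.

Let $C$ be the smooth completion of $\mathcal Z_w$, with the points over the special values removed. It maps to $\Res_{\mathcal A/k}Y$.

\emph{Step 3: Real points.} A complex conjugation $c'$ acts freely on $\Hom_k(E,\Qbar)$. Suppose that $c'$ fixes a value $t$ at which the divisors are reduced. Choose any ordering of $D_\sigma(w,t)$ for one $\sigma$ in each orbit, and transport it by $c'$. This gives a point fixed by $c'$. Taking $t=\infty$ shows that $C$ is real.

Now take $t=t_a$ and a pair $(\alpha,\beta)$. Choose $\gamma$ as in Lemma \ref{lem:Lambda}, and put $c'=c\gamma$. Then $c'$ fixes $t_a$, and we have $c'\circ\alpha=c\circ\beta$ and $c'(a)=c(a)$. Starting from an ordering with $y_\alpha=a$, we get a point of $\mathcal Z_{a,\alpha,\beta}$ over $w$ which is fixed by $c'$. By the choice of $w$, every point at infinity of $C$ is $G_K$-conjugate to one of these points. So it too is fixed by a complex conjugation.

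\emph{Step 4: Conclusion.} The points of $C$ over $t=\infty$ are integral for the domain induced by $\Omega$, because $D$ is integral. So this domain pulls back to a domain on $C$. By Proposition \ref{prop:curves}(a) and Lemma \ref{lem:formal}(d), it has infinitely many integral $k$-points.

For each of them, the points $y_\alpha$ with $\alpha\in\Lambda$ are $\Omega$-integral. They are rational over $L$ because $G_L$ acts trivially on $\Lambda$. Their sum $D_{\mathrm{id}}(w,t)$ is a nonconstant function of $t$, so infinitely many points occur.
\end{proof}

\section{The local-global principle}

To pass from a variety to a curve, we must avoid creating new units.

\begin{lemma}\label{lem:curve}
Let $X$ be a normal, geometrically integral affine variety over $M$ of positive dimension, and let $\Phi\subseteq X(\Qbar)$ be finite. There are a smooth, geometrically connected affine curve $Y$ over $M$ and a finite morphism $Y\to X$ whose image contains $\Phi$, such that $M[X]^\times/M^\times\to M[Y]^\times/M^\times$ is bijective.
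\end{lemma}
\begin{proof}
We may assume $\dim X\geq2$. Blow up the closed points under $\Phi$, compactify, and resolve singularities. We get a smooth projective variety $\widetilde X$ with an open subset $X'$ which is proper and birational over $X$. Its complement is a union of prime divisors $D_j$. Each point of $\Phi$ is the image of a complete divisor in $X'$. By normality, $X$ and $X'$ have the same units.

Cut $\widetilde X$ down to a smooth surface by general hyperplanes. The $D_j$ remain prime and distinct, and $\Pic\widetilde X$ injects into the Picard group of the surface by the Lefschetz theorem. On the surface, take a general Lefschetz pencil in three times a very ample class.

Its members are irreducible. Otherwise a member $C$ would have two components meeting once. If $a,b\geq3$ are their intersection numbers with $C$, the Hodge index theorem would give $(a-1)(b-1)\leq1$. It follows that $\Pic\widetilde X$ injects into the Picard group of the generic member over $\Qbar(t)$.

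Silverman's theorem \cite[Theorem C]{Sil83} says that, for an abelian variety over $\Qbar(t)$ without constant part, specialization is injective outside a set of bounded height. A constant abelian variety over $\PP^1$ has only constant sections, and torsion specializes injectively. So the same holds for the Jacobian of the generic member. Thus $\Pic\widetilde X\to\Pic C_t$ is injective when $t$ has large height.

By Weissauer's theorem \cite[Theorem 13.9.1]{FJ08}, the field $M$ is Hilbertian, being a proper finite extension of a Galois extension of $\QQ$. So, for $t$ in a Hilbert subset of $M$, the curve $C_t$ is smooth and the schemes $D_j\cap C_t$ are distinct reduced closed points. A Hilbert set contains a pair $t,t+n$ for any $n$, so it contains elements of large height.

Take such a $t$, and put $Y=C_t\cap X'$. This curve meets every complete divisor in $X'$, so its image contains $\Phi$. A unit of $M[Y]$ has a divisor of the form $\sum n_jD_j\cap C_t$. By injectivity, $\sum n_jD_j$ is the divisor of a unit of $M[X]$. Conversely, a unit of $M[X]$ which is constant on $Y$ has zero divisor.
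\end{proof}

Suppose that $X(\OO_v)\neq\emptyset$ for all $v$, and that $u_1,\dots,u_r$ are units which are multiplicatively independent modulo constants. For large $n$, the map $X^{2n}\to\Gm^r$ given by $\prod u(P_j)/u(P'_j)$ is surjective on the locus where it is smooth. By Lemma \ref{lem:formal}(b), the sets $U_v$ of Theorem \ref{thm:intro_LGP} are cosets of open subgroups, and they form a domain on $\Gm^r$.

\begin{theorem}\label{thm:LGP}
Let $L$, $X$, $u$ and $U_v$ be as in Theorem \ref{thm:intro_LGP}. The following are equivalent.
\begin{enumerate}[(a)]
\item $X(\OO_L)$ is nonempty.
\item Some $t\in(L^\times)^r$ lies in every $U_v$.
\item $X(\OO_L)$ is Zariski dense.
\end{enumerate}
\end{theorem}
\begin{proof}
Only (b)$\Rightarrow$(c) needs proof, and we may assume $\dim X\geq1$. Choose $M\subseteq L$ over which $X$, $u$ and $t$ are defined. Extend $u$ multiplicatively to zero-cycles.

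We can write $t=u(z)$ for a cycle $z$ of degree one on $X(\Qbar)$. This cycle is supported in $X(\OO_v)$ away from finitely many primes. The remaining places form finitely many orbits over a number field of definition. So there is a finite set $\Phi$ such that, for every $v$, we have $t=u(z_v)$ for a cycle $z_v$ of degree one supported in $\Phi\cap X(\OO_v)$. Add to $\Phi$ a point outside a given proper closed subset of $X$.

Take $Y$ from Lemma \ref{lem:curve}, and let $\Omega_v$ be the preimage of $X(\OO_v)$. Lift the cycles $z_v$ to $Y$. By Theorem \ref{thm:points}, it suffices to find an $\Omega$-integral divisor of degree one over $M$.

Let $J^m$ classify line bundles of degree $m$ on $\overline Y$ with a trivialization along $S$. Then $J^0$ is the generalized Jacobian. It is a semi-abelian variety whose group of geometric characters is $\Qbar[Y]^\times/\Qbar^\times$; see \cite[Chapter V]{Ser88}. The map $u$ on divisors factors as
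\[
\Sym^mY\longrightarrow J^m\longrightarrow\Gm^r.
\]
For $m\geq2g+s$, the first arrow is a smooth surjection whose fibres are affine spaces \cite[\S3]{MB89}. The $u_j$ form a basis of the $G_M$-invariant characters of $J^0$. So $B=\ker(J^0\to\Gm^r)$ is connected, and $\Hom_M(B,\Gm)=0$. By Theorem \ref{thm:semiab}, the fibres of $\Sym^mY\to\Gm^r$ over $M$-points are Skolem.

Let $W_{m,v}\subseteq(\Qbar^\times)^r$ be the set of values of $u$ on effective divisors of degree $m$ supported in $\Omega_v$. We claim that there is an effective integral divisor $D$ over $M$, of degree at least $2g+s$, such that
\begin{equation}\label{eq:shift}
t\,u(D)\in W_{1+\deg D,\,v}\quad\text{for all }v.
\end{equation}
By Theorem \ref{thm:MB}(a), there is an effective integral divisor $D_0$ over $M$ of some degree $m_0\geq2g+s$. The sets $W_{m_0,v}$ form a domain. Away from finitely many primes they contain $(\OO_v^\times)^r$, and $t$ and the values of $u$ on $\Omega_v$ are units. At those places, \eqref{eq:shift} holds for every integral $D\geq D_0$.

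The other places form finitely many orbits over a number field $K\subseteq M$ over which everything is defined. For one $v$ in each orbit, write $z_v=z_v^+-z_v^-$ with $z_v^\pm$ effective. By Theorem \ref{thm:MB}(a), we can approximate the points of $z_v^-$ by $\Omega$-integral points. This gives a divisor $z'_v$ with $u(D_0)u(z'_v)/u(z_v^-)\in W_{m_0,v}$. Let $D_1$ be an effective integral divisor over $K$ which dominates all the $z'_v$. For $D=D_0+D_1$ we have
\[
t\,u(D)=\frac{u(D_0)u(z'_v)}{u(z_v^-)}\cdot u(z_v^++D_1-z'_v),
\]
which proves \eqref{eq:shift}.

The fibre over $t\,u(D)$ now contains an integral effective divisor over $M$ of degree $1+\deg D$. Subtracting $D$ gives the required divisor of degree one.
\end{proof}

We next express condition (b) by a single integer. Let $X$ be geometrically integral over $M$, with $X(\Zbar)\neq\emptyset$. Let $u$ be any tuple of $r$ units of $M[X]$ which are independent modulo constants. Define
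\[
\theta=\prod_{\sigma\in\Hom_k(M,\Qbar)}(u^\sigma)^{\varepsilon(\sigma)}:\ \Res_{M/k}X\longrightarrow T^r.
\]
Let $\beta_v$ be any value of $\theta$ on $\prod_\sigma X^\sigma(\OO_v)$, and let $H_v$ be the open subgroup generated by the ratios of such values. The integers $n$ for which
\begin{equation}\label{eq:index}
T^r(k)\cap\bigcap_v\beta_v^nH_v\neq\emptyset
\end{equation}
form a subgroup of $\ZZ$. Let $e(M,u)\geq0$ be its generator.

\begin{corollary}\label{cor:index}
If $X$ has an integral point over a finite extension $M'$ of $M$, then $e(M,u)$ divides $[M':M]$. In particular $e(M,u)>0$. Conversely, suppose that $L\supseteq M$ is wide, that $X$ is normal, and that $u$ is a basis of $L[X]^\times/L^\times$. If $e(M,u)$ divides $[L:M]$, then $X(\OO_L)\neq\emptyset$.
\end{corollary}
\begin{proof}
Put $n=[M':M]$. The domain $(U_v)$ induces a domain on $\Res_{M'/k}\Gm^r$, whose image in $T^r$ is $(\beta_v^nH_v)$. By Corollary \ref{cor:TM}, condition \eqref{eq:index} holds if and only if some $t\in(M'^\times)^r$ lies in every $U_v$. The first claim follows by taking $t=u(P)$. The second follows from Theorem \ref{thm:LGP}.
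\end{proof}

\begin{corollary}\label{cor:big}
Let $L$ be wide, and suppose that every positive integer divides $[L:k(i)]$. If $X$ is a geometrically integral affine variety over $L$ with $X(\Zbar)\neq\emptyset$, then $X(\OO_L)\neq\emptyset$.
\end{corollary}
\begin{proof}
Apply Corollary \ref{cor:index} to the normalization of $X$. Here and below, we embed the normalization by adding coordinates which are integral over the $\OO_L$-algebra generated by the old ones. Its integral points are then exactly the points above integral points of $X$.
\end{proof}

\begin{remark}\label{rem:finite}
Theorem \ref{thm:LGP} fails over every $M$. Put $n=[M:k(i)]$. Consider the curve defined by the equations $(1-ax)y_a=1$, where $a$ runs through the numbers $3j$ and $3(2+i)j$ for $1\leq j\leq n$. Given an $\OO_M$-point, put $f(t)=N_{M/k(i)}(1-tx)$. Each $f(a)$ is a unit congruent to $1$ modulo $3$, so it lies in $k$ by \cite[Corollary 2.7]{Spr24}. By interpolation, both $f(t)$ and $f((2+i)t)$ have coefficients in $k$. No positive power of $2+i$ is real, so $f=1$. Thus $x=0$ gives the only integral point.
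\end{remark}

\section{Decidability and definability}

We use A.~Robinson's theorem that algebraically closed nontrivially valued fields have effective quantifier elimination, uniformly in the residue characteristic \cite{Rob56}. In particular, first-order statements about $(\Qbar,v)$ with algebraic parameters can be decided.

\subsection{Computing the obstruction}
The group $H_v$ is defined by generators, so we first need to know that it is definable.

\begin{lemma}\label{lem:local}
Let $X$ be an irreducible closed subvariety of affine space over $\Qbar$, and let $v\mid p$. Let $\theta:X\to\Gm^r$ be a morphism whose coordinates are multiplicatively independent modulo constants. Suppose that $X(\OO_v)\neq\emptyset$ and that each coordinate has constant absolute value on it. Let $H$ be the group generated by the ratios $\theta(P)/\theta(P')$ with $P,P'\in X(\OO_v)$.
\begin{enumerate}[(a)]
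\item There is an $n$ such that every element of $H$ is a product of $n$ such ratios.
\item There are a subtorus $T'\subseteq\Gm^r$ and an integer $b\geq1$ such that $T'(\OO_v)\subseteq H$ and $h^b\in T'(\OO_v)\cdot(1+p^2\OO_v)^r$ for all $h\in H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R\subseteq\OO_v$ be the strict henselization of the ring of integers of a large number field. By the reduced fibre theorem \cite{BLR95}, we may assume that the normalization $\mathcal Z$ of the closure of $X\times X$ in affine space over $R$ has reduced special fibre. The ratio map has unit values on $\mathcal Z(\OO_v)$. So it extends to a morphism from $\mathcal Z$ to $\mathcal G_0=(\Gm^r)_R$.

Suppose that it has been lifted to a smooth affine model $\mathcal G_j$ of $\Gm^r$. The image of the special fibre is a constructible set over $\overline{\mathbb F}_p$. It generates a closed subgroup in boundedly many steps. Let $\mathcal G_{j+1}$ be the dilatation of $\mathcal G_j$ along this subgroup, taken with its reduced structure \cite[\S3.2]{BLR90}. It is again a smooth affine group scheme, and the morphism lifts to it.

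The group $H$ is open and lies in every $\mathcal G_j(\OO_v)$. So the Lie algebras of the $\mathcal G_j$ all contain a fixed lattice. A dilatation along a subgroup of positive codimension makes the Lie algebra strictly smaller. We therefore reach a model $\mathcal G$ whose special fibre is generated by the image.

For some $n$, the product map $\mathcal Z^n\to\mathcal G$ is then onto on special fibres. By generic flatness and the fibrewise criterion, it is flat above a dense open subset of the special fibre. Every point of $\mathcal G(\OO_v)$ reducing into this subset lifts to $\mathcal Z^n(\OO_v)$, because $\OO_v$ is henselian with algebraically closed fraction field. Every point of $\mathcal G(\OO_v)$ is a product of two such points. This proves (a), and also that $H=\mathcal G(\OO_v)$.

For (b), let $T'$ be the subtorus whose reduction is the identity component of the image of the special fibre of $\mathcal G$ in $\Gm^r$. If a character is trivial on $T'$, a fixed power of it is congruent to $1$ on $\mathcal G$ modulo the uniformizer of $R$. A further fixed power is congruent to $1$ modulo $p^2$. This gives $b$.

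Let $\zeta\in T'$ have finite order prime to $p$. Some $h\in H$ has the same reduction as $\zeta$, and $\zeta$ is a limit of powers of $h$. Since $H$ is open, $\zeta\in H$. The reductions of these points are Zariski dense in the reduction of $T'$. So every regular function on $\mathcal G$ restricts to a Laurent polynomial on $T'$ with integral coefficients. Hence $T'(\OO_v)\subseteq\mathcal G(\OO_v)$.
\end{proof}

\begin{prop}\label{prop:compute}
The integer $e(M,u)$ can be computed from $X$, $M$ and $u$.
\end{prop}
\begin{proof}
The field $M$ is given by a generator over $k$. Its $k$-embeddings can be listed, because the image of $G_k$ in any finite Galois group over $\QQ$ is generated by the complex conjugations.

For some $n$, the products of $n$ ratios of values of $\theta$ form exactly $(\OO_v^\times)^r$ away from finitely many primes. Quantifier elimination lets us find such an $n$ and such a set of primes. We enlarge this set so that $\beta_v$ is a unit away from it. Call the places above these primes \emph{bad}. They form finitely many orbits over any number field.

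\emph{Step 1: Removing unbounded directions.} Let $V\subseteq\QQ^r$ be spanned by the valuation vectors of the elements of all the $H_v$. Quantifier elimination at the bad places computes $V$. Let $T_V\subseteq T^r$ be the corresponding subtorus, which is a direct factor. We claim that \eqref{eq:index} is equivalent to the same condition in $T^r/T_V$.

Every $v$-adic unit has a power in the open group $H_v$. So $V$ is spanned by cocharacters $\lambda_1,\dots,\lambda_l$ with $\lambda_j(p_j)\in H_{v_j}$ for some $v_j\mid p_j$. Given a solution in $T^r/T_V$, lift it to $T^r(k)$. The possible corrections of the lift form a domain on $T_V$. Pull this domain back by $\prod\lambda_j:T^l\to T_V$. At $v_j$, the result is invariant under multiplying the $j$th coordinate by $p_j$. We can therefore find an integral $k$-point one coordinate at a time, by Proposition \ref{prop:curves}(b). This proves the claim.

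We replace $\theta$ by its composite with $T^r\to T^r/T_V$, and keep the notation. Lemma \ref{lem:local} now applies at every place. At each bad place we search for $n$, $T'_v$ and $b$ as in that lemma. Each of the required properties is a first-order statement; for (a), it says that the products of $n$ ratios form a group. We may take the same $b$ for all $v$.

\emph{Step 2: Reducing to finitely many roots of unity.} Search for a point of $X(\Zbar)$. If it has degree $d$ over $M$, it gives a solution $\theta_1$ of \eqref{eq:index} for $n=d$. Choose $\theta_0\in T^r(k)$ with $\theta_0^d=\theta_1$. It remains to decide \eqref{eq:index} for each divisor $n$ of $d$.

Any solution has the same valuations as $\theta_0^n$. By Kronecker's theorem it equals $\zeta\theta_0^n$, with $\zeta$ of finite order. Then $\zeta^d\in H_v$ for all $v$. The group $1+p^2\OO_v$ is torsion-free, so $\zeta^{db}$ lies in the intersection of the tori $T'_v$ at the bad places.

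Let $T_0$ be the identity component of this intersection. Its torsion points lie in every $H_v$, so $\zeta$ matters only modulo $T_0$. This leaves a computable finite list of candidates. Each candidate satisfies the conditions at the places which are not bad. At the bad places it can be tested by finitely many first-order statements.
\end{proof}

\subsection{Hilbert's Tenth Problem over $\OO_L$}
\begin{theorem}\label{thm:H10}
Let $L$ be wide. If $L$ and the set of divisors of $[L:k(i)]$ are decidable, then there is an algorithm which decides whether a closed subvariety $X\subseteq\Aff^N_\Qbar$ has a point in $\OO_L^N$.
\end{theorem}
\begin{proof}
We use recursion on the dimension, and we may assume that $X$ is irreducible. Since $L$ is decidable, we can factor polynomials over $L$ and list the $G_L$-conjugates of $X$. If some conjugate $\sigma X$ differs from $X$, we replace $X$ by $X\cap\sigma X$.

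Otherwise $X$ is defined over $L$. It has an $\OO_L$-point if and only if its singular locus or its normalization does. So we may assume that $X$ is normal. By Rumely's algorithm \cite{Rum86}, we may also assume that $X(\Zbar)\neq\emptyset$.

Now run two searches. The first looks for a point of $X(\OO_L)$. The second runs through the fields $M\subseteq L$ over which $X$ is defined, and the tuples $u$ of units of $M[X]$ which are independent modulo constants. Independence is certified by the dominance of some product map $X^{2n}\to\Gm^r$. This search looks for a pair such that $e(M,u)\,[M:k(i)]$ does not divide $[L:k(i)]$.

By Proposition \ref{prop:compute}, both searches are effective. By Corollary \ref{cor:index}, exactly one of them succeeds.
\end{proof}

\begin{corollary}\label{cor:examples}
Hilbert's Tenth Problem is decidable over the ring of integers of each of the following fields: the maximal abelian extension of $\Qtr$, the maximal abelian extension of $\Qtr(i)$, the maximal solvable extension of $\Qtr$, and $\Qtr(i,\sqrt[n]2:n\geq1)$.
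\end{corollary}
\begin{proof}
Since $G_k$ is generated by involutions, the first field has a Galois group of exponent $2$ over $k$. It is infinite because $k$ has infinitely many orderings. So the divisors of its degree over $k(i)$ are the powers of $2$.

The field $k(i)$ contains all roots of unity. Its number subfields are totally real or CM, so $\sqrt2$ is not a proper power in it. By Kummer theory, the last field has Galois group $\widehat\ZZ$ over $k(i)$, and its subextension of degree $n$ is $k(i,\sqrt[2n]{2})$. Hence every integer divides the degree of each of the last three fields.

In all four cases, membership is decided by computing a finite Galois group over $k$.
\end{proof}

\subsection{Existential and first-order definitions}
The next argument adapts one that Fehm \cite{Feh10} used for large fields.

\begin{corollary}\label{cor:dioph}
If $L$ is wide, every infinite existentially definable subset of $\OO_L$ generates the field $L$. In particular, neither $\ZZ$ nor $\Ztr$ is existentially definable in $\OO_L$, even with parameters.
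\end{corollary}
\begin{proof}
An element $x$ is nonzero if and only if it divides $(2y-1)(3y-1)$ for some $y$. So the given set is the image of some $X(\OO_L)$ under a coordinate $x$. Replace $X$ by a component of the Zariski closure of $X(\OO_L)$ on which $x$ is nonconstant. Choose a smooth point $P\in X(\OO_L)$ where $dx\neq0$.

For $a\in L$, consider the subvariety of $X^2$ defined by
\[
x(P_1)-x(P)=a\,(x(P_2)-x(P)).
\]
It is smooth at $(P,P)$, and $x(P_2)$ is nonconstant on the component through this point. Theorem \ref{thm:LGP}, applied to the normalization of that component, gives an integral point with $x(P_2)\neq x(P)$. So $a$ is a ratio of differences of elements of the set.
\end{proof}

We finish with the first-order definition. The congruence in it is a variant of the one used in \cite{MRS24}.

\begin{prop}\label{prop:definable}
Let $k(i)\subseteq L\subseteq\Qbar$, and suppose that some power of a prime $\ell$ does not divide $[L:k(i)]$. Then $\Ztr$ and $\ZZ$ are first-order definable in $\OO_L$.
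\end{prop}
\begin{proof}
Put $\mathcal U=\OO_L^\times\cap(1+\ell^2\OO_L)$. Let $\psi(x)$ say that for every $\nu\in\mathcal U$ there are $\nu'\in\mathcal U$ and $a,b\in\OO_L$ with
\[
(1+\ell a)\,\ell\,\big(\nu'-1-x(\nu-1)\big)=b(\nu-1)^2.
\]
The existence of $a$ and $b$ means that $\nu'\equiv1+x(\nu-1)$ modulo $(\nu-1)^2/\ell$ at every $v\mid\ell$. We show that $\psi$ defines $\Ztr$. This suffices, because $\ZZ$ is definable in $\Ztr$; see \cite{Rob62,Spr26}.

For $M\subseteq L$, the norm to $k(i)$ of an element of $\mathcal U\cap M$ lies in $k$, by \cite[Corollary 2.7]{Spr24}. So $\mathcal U\cap M\subseteq T_M(k)$.

Let $x\in\Ztr$ and $1\neq\nu\in\mathcal U\cap M$. For $v\mid\ell$, the point $(\exp(x\log\sigma\nu))_\sigma$ lies in $T_M(\CC_v)$ and satisfies the required congruences. So these congruences at $\ell$, together with the condition of being a unit elsewhere, define a domain on $T_M$. Corollary \ref{cor:TM} provides $\nu'$.

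Conversely, suppose that $\psi(x)$ holds, with $x\in M$. Fix $v\mid\ell$ and $\nu\in\mathcal U\cap M$. Applying $\psi$ to $\nu^{\ell^j}$ gives a unit $\nu_j$ in a finite extension $M_j\subseteq L$ of $M$. For each $k$-embedding $\rho$ of $M_j$,
\[
\log\rho\nu_j\equiv\ell^j\rho(x)\log\rho\nu\pmod{\ell^{2j}}.
\]
Sum these congruences with signs $\varepsilon(\rho)$. The left side vanishes, and the power of $\ell$ in $[M_j:M]$ is bounded. Letting $j\to\infty$, we get
\[
\sum_{\sigma\in\Hom_k(M,\Qbar)}\varepsilon(\sigma)\sigma(x)\log\sigma\nu=0.
\]
Let $f(z)=\sum_\sigma\varepsilon(\sigma)\sigma(z)$, which is a nonzero $k$-linear map $M\to ki$. If $z\in\ell^2\OO_M$ and $f(z)=0$, then $(\exp\sigma z)_\sigma$ is a point of $T_M$ at each place above $\ell$. By Corollary \ref{cor:TM}, it is a limit of elements of $\mathcal U\cap M$. Hence $f(xz)=0$.

It follows that there is $a\in k$ with $f((x-a)z)=0$ for all $z\in M$. Therefore $x=a$ is totally real.
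\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_example}]
Part (a) is in Corollary \ref{cor:examples}. Part (b) is Proposition \ref{prop:definable} with $\ell=3$.
\end{proof}

\end{document}
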